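# On Composite Foster Functions for Strongly Pinned Oscillator Networks: Steady States on Arbitrary Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finitely many oscillators with polynomial pinning of degree at least four, joined by linear springs, with Langevin heat baths at some of the sites. The main example is the $\varphi^4$ lattice. For every connected graph, every nonempty set of baths and all positive temperatures, we prove that a bounded set is recurrent and that a steady state exists. No controllability hypothesis is needed, and the noiseless dynamics may have undamped orbits of arbitrarily large energy. For even potentials, we show that all initial conditions converge in total variation to one steady state if and only if the network has no proper synchrony subspace. The convergence is then at least stretched exponential. The proofs use composite Foster functions and a negative Itô term that interference between oscillators cannot cancel. We apply the results to lattices of any shape and dimension.

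## 1. Introduction

Composite Lyapunov functions certify the stability of systems with several time scales by combining, with suitable weights, functions attached to the slow and fast motions [1]. Poveda and Abdelgalil [2] recently developed composite Foster functions that yield recurrence for stochastic hybrid systems. A recurrence problem with several time scales also lies at the base of nonequilibrium statistical mechanics: does a Hamiltonian crystal in contact with heat baths at different temperatures have a steady state [3]?

For chains, the answer is positive when the springs grow at least as fast as the pinning [4, 5, 6]. The network theorem of Cuneo, Eckmann, Hairer and Rey-Bellet [7] keeps this growth condition. It adds a combinatorial condition, under which control spreads from the baths one site at a time. The growth condition excludes the $\varphi^4$ lattice, a basic model for Fourier's law [8]. In that model an oscillator with large energy, called a breather, moves too fast for its neighbors to follow and almost decouples. Hairer and Mattingly [9] proved existence for three such oscillators in a row and left larger systems open. Related results concern three and four rotors [10, 11], energy decay in noiseless chains [12, 13], and weakly anharmonic chains [14]. General graphs present a second obstruction, absent from chains driven at their ends: the signals of several breathers can cancel at the baths, so that friction removes no energy at all.

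This paper overcomes both obstructions for networks with linear springs. Theorem 1 gives recurrence and a steady state on every connected graph, wherever the baths are placed. Theorem 2 gives a necessary and sufficient condition for ergodicity. The main observation is that the noise reaching a breather weakens as its frequency grows. This produces a negative Itô drift in its action. Different breathers Poisson-commute, so these drifts add even when the signals cancel. The drift is much smaller than the available uniform bounds on the cross terms. Following the composite construction of [2], we therefore bound the cross terms by the dissipation of auxiliary functions, which we add with small weights. The theorems of [2] do not apply directly, because our flows are stochastic and our fast dynamics do not contract.

We give two applications: (a) lattices of identical oscillators, where ergodicity becomes a property of the graph; and (b) ergodic networks whose noiseless dynamics have undamped orbits of arbitrarily large energy.

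Several other ingredients come from earlier work. The decomposition into resonant cells, the normal form and the use of convexity follow Nekhoroshev [15]; see [16] for related ideas in oscillator chains. Averaging correctors were used in [9, 10, 11], and the leading term in Lemma 3 was computed formally for one breather in [9]. Lemma 6 is a hypocoercivity estimate in the style of [17]. Bracket conditions for polynomial networks were studied in [18], synchrony patterns in [19], and our irreducibility argument is Hairer's [20].

## 2. Preliminaries

**Notation:** The Poisson bracket is $\{f,g\}=\nabla_qf\cdot\nabla_pg-\nabla_pf\cdot\nabla_qg$. We write $\operatorname{dist}$ for graph distance and $\mathbf e_i$ for coordinate vectors. Positive constants $c,C$ may change from line to line.

**Langevin Networks:** Given a graph on $\{1,\dots,n\}$, let
$$H=\tfrac12|p|^2+U(q),\qquad U(q)=\sum_iU_i(q_i)+\tfrac12\sum_{\text{edges }\{i,j\}}c_{ij}(q_i-q_j)^2 .$$
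Given a set $B$ of bath sites and independent Brownian motions $\mathsf w_i$, the dynamics on $\mathbb R^{2n}$ are
$$dq_i=p_i\,dt,\qquad dp_i=-\partial_{q_i}U\,dt+\mathbb 1_{i\in B}\big(-\gamma_ip_i\,dt+\sqrt{2\gamma_iT_i}\,d\mathsf w_i\big).\tag{1}$$
Sums over $b$ run over $B$. With $X_b=\partial_{p_b}=\{q_b,\cdot\}$, the generator satisfies
$$\mathcal L=\{\cdot,H\}+\sum_b\gamma_b(T_bX_b^2-p_bX_b),\qquad \mathcal LH=\sum_b\gamma_b(T_b-p_b^2).\tag{2}$$
When $H$ has compact sublevel sets, (2) rules out explosion, and the transition kernels $\mathsf P_t$ are Feller. A *steady state* is an invariant probability measure. For fixed $\beta>0$,
$$\mathcal Le^{\beta J}=\beta e^{\beta J}\mathcal G(J),\qquad \mathcal G(J):=\mathcal LJ+\beta\sum_b\gamma_bT_b(X_bJ)^2.\tag{3}$$

**Ergodicity Criteria:** Let $\mathfrak h$ be the smallest Lie algebra of vector fields that contains the $X_b$ and is stable under brackets with the drift of (1). *Hörmander's condition* says that $\mathfrak h$ spans $\mathbb R^{2n}$ at every point. Theorem 2 uses two published results.

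**(R1)** [21] Under Hörmander's condition, $\mathsf P_t(x,\cdot)$ has a density that is jointly smooth in all variables for $t>0$. Every steady state has a smooth density.

**(R2)** [22, Thms. 3.10 and 3.11] Suppose that $\mathsf P_1$ is irreducible and that compact sets are petite. Suppose that a smooth $V\ge1$ satisfies $\mathcal LV\le-\phi(V)$ outside a compact set, where $\phi$ is positive, increasing, differentiable and concave, with $\phi'\to0$ at infinity. Then there is a steady state $\pi$ with
$$\|\mathsf P_t(x,\cdot)-\pi\|_{TV}\le \frac{CV(x)}{\phi(H_\phi^{-1}(t))},\qquad H_\phi(u)=\int_1^u\frac{ds}{\phi(s)}.$$

## 3. A Class of Strongly Pinned Networks

The following assumption holds throughout.

**Assumption 1.** The graph is connected, $B\neq\emptyset$, and all $c_{ij},\gamma_b,T_b$ are positive. For some integer $m\ge2$, each $U_i$ is a polynomial with leading term $\kappa_iq^{2m}/(2m)$, where $\kappa_i>0$.

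Fix $0<\beta<1/\max_bT_b$, and set
$$a=\frac1{m-1}\in(0,1],\qquad r=2a+2=2ma\in(2,4].$$
Let $H_0=\sum_ih_i$, where $h_i=p_i^2/2+\kappa_iq_i^{2m}/(2m)$. Let $\sigma$ solve $\sigma''=-\sigma^{2m-1}$ with minimal period $2\pi$. It has mean zero, and $\sigma_t$ denotes its periodic $t$-fold primitive with mean zero. Away from the origin, oscillator $i$ has angle $\varphi_i$, frequency $\omega_i$ and action $I_i$ given by
$$q_i=\alpha_i\omega_i^a\sigma(\varphi_i),\quad p_i=\alpha_i\omega_i^{a+1}\sigma'(\varphi_i),\quad I_i=\iota_i\omega_i^{r-1},\quad h_i=\tfrac{r-1}{r}\iota_i\omega_i^r .$$
Here $\alpha_i,\iota_i>0$ are constants and $\{\varphi_i,I_i\}=1$. We put $\omega_i=0$ at the origin. At infinity, $H=(1+o(1))H_0\asymp|\omega|^r$.

The separation of time scales comes from the next lemma, which is proved in the Appendix.

**Lemma 1.** Let $\varepsilon\in(0,1)$. For each $z\in\mathbb Z_{\ge0}^n$ with $\lambda=|z|$ large, there are $\mu\in[\lambda^{-\varepsilon(20n)^n},\lambda^{-\varepsilon}]$ and a nonzero $k\in\mathbb R^n_{\ge0}$ such that $|k-z|\le n\lambda\mu^{19n}$ and
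$$\ell\cdot k=0\quad\text{or}\quad|\ell\cdot k|\ge\mu\lambda\qquad\text{for all }\ell\in\mathbb Z^n\text{ with }|\ell|\le\lambda^\varepsilon .$$

For each $z$, fix such a pair and define
$$\Delta=\mu\lambda,\qquad\theta=\mu^{5n},\qquad y=\theta\Delta,\qquad\Gamma=\lambda/y .$$
The *fast sites* form the set $F=\{i:k_i>0\}$, and $\Delta\le k_i\le2\lambda$ on $F$. The *cell* of $z$ is $\mathcal C_z=\{|\omega-k|_\infty\le2y\}$. We use the scaled coordinates
$$\Big(\varphi_i,\ \frac{I_i-\iota_ik_i^{r-1}}{yk_i^{r-2}}\Big)\quad(i\in F),\qquad\Big(\frac{q_i}{y^a},\ \frac{p_i}{y^{a+1}}\Big)\quad(i\notin F).$$
There are finitely many possible sets $F$. For each of them, the cells lie in a fixed compact set of scaled coordinates.

All estimates refer to $\lambda\to\infty$ and are uniform in $z$ on compact sets of scaled coordinates.

- $f=O(x)$ means that $f$ and each of its derivatives in scaled coordinates are bounded by a constant times $x$. An operator is $O(x)$ if it maps $O(x')$ into $O(xx')$ for all $x'$.
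- $O^*(x)$ means $O(\Gamma^Cx)$.
- $f\equiv g$ means $f-g=O(\lambda^{-j})$ for every $j$.
- $f\lesssim g$ means $f\le C'\Gamma^Cg$ pointwise. The symbol $o(\cdot)$ is also pointwise.

Only finitely many exponents $C$ of $\Gamma$ occur, and none depends on $\varepsilon$, although multiplicative constants may. Since $\Gamma\le\lambda^{6n\varepsilon(20n)^n}$, we can fix $\varepsilon$ so small that $\Gamma^C\lambda^{-a}\to0$ for all these exponents. Note that $\theta^{-1}$, $\mu^{-2n}$ and $\lambda^{\varepsilon n}$ are at most $\Gamma$.

In scaled coordinates, the Poisson bracket has constant coefficients. If $f=O(x)$ and $g=O(x')$, then
$$\{f,g\}=O(xx'y^{1-r}).\tag{4}$$
If one of $f,g$ depends only on the fast sites, this improves to
$$\{f,g\}=O(xx'\Delta^{2-r}/y).\tag{5}$$

### 3.1 Boundary Layer Dynamics

The fast motion is the rotation generated by
$$\Lambda=\sum_{i\in F}k_iI_i,\qquad\partial:=\{\cdot,\Lambda\}=\sum_{i\in F}k_i\partial_{\varphi_i}.$$
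The operator $\{\cdot,H_0\}-\partial$ is $O(y)$. Indeed, $\omega_i-k_i=O(y)$ on $F$, and at the other sites the free motion is $y$ times a fixed polynomial vector field.

Expand $f$ in Fourier modes $e^{\mathrm i\ell\cdot\varphi}$ of the fast angles, and let $f_\nu$ be the sum of the modes with $\ell\cdot k=\nu$. Define
$$\bar f=f_0,\qquad\tilde f=f-\bar f,\qquad Rf=\sum_{|\nu|\ge\Delta}\frac{f_\nu}{\mathrm i\nu}.$$
We call $f$ *resonant* if $f=\bar f$. Averaging is $O(1)$, and $R$ is $O(1/\Delta)$. Both commute with differential operators whose coefficients are resonant.

Let $f$ be real and $O(\lambda^C)$. Its modes with $|\ell|>\lambda^\varepsilon$ are negligible, so Lemma 1 gives $\partial Rf\equiv\tilde f$. Also $\overline{f^2}=\sum_\nu|f_\nu|^2$, and the remaining modes account for at most $C\lambda^{\varepsilon n}$ values of $\nu$. Hence, using Cauchy–Schwarz, for all fixed $t,j\ge0$,
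$$\overline{(\Delta Rf)^2}\le\overline{f^2},\qquad|(\Delta R)^tf|^2\lesssim\overline{f^2}+\lambda^{-j}.\tag{6}$$

**Lemma 2.** There are a canonical map $\Psi$, with $\Psi-\mathrm{id}=O^*(\lambda^{-a})$ in scaled coordinates, and a resonant $N=O(\lambda^{r-a})$ such that $H\circ\Psi\equiv H_0+N$.

The proof is in the Appendix. We work in the new coordinates until the end of the proof of Proposition 1. Thus $Q_i=q_i\circ\Psi$ and $P_i=p_i\circ\Psi$, and $H$, $\mathcal L$, $X_b=\{Q_b,\cdot\}$ denote the pulled-back objects. The symbols $\Lambda,H_0,\varphi_i,\omega_i$ denote the usual functions of the new coordinates.

The vector field $A=\{\cdot,H_0+N\}$ has resonant coefficients, and
$$A\Lambda=0,\qquad A-\{\cdot,H_0\}=O^*(\lambda^{1-a}),\qquad A-\partial=O(y),\qquad P_i\equiv AQ_i.\tag{7}$$
Moreover, $Q_i=O(\lambda^a)$, $P_i=O(\lambda^{r/2})$ and $X_b=O^*(\lambda^{-r/2})$. For $i\notin F$, we have $Q_i=O(y^a)$.

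### 3.2 Reduced Stochastic Dynamics

Put $u_i=\tilde Q_i$ and $v_i=\partial u_i$. Then $X_b\Lambda=v_b$, so
$$\mathcal L\Lambda\equiv\sum_b\gamma_b(T_bX_bv_b-P_bv_b).\tag{8}$$
We first compute the signal $u_i$ that reaches site $i$. Let $d_i=\operatorname{dist}(i,F)$. Let $w_{ij}>0$ be the sum, over shortest paths from $i$ to $j$, of the products of their spring constants, with $w_{jj}=1$. Define
$$u_i^0=\sum_{j\in F:\ \operatorname{dist}(i,j)=d_i}w_{ij}\,\alpha_j\,\omega_j^{a-2d_i}\sigma_{2d_i}(\varphi_j).$$

**Lemma 3.** For all $i$, we have $u_i=O(\lambda^a\Delta^{-2d_i})$ and $u_i-u_i^0=O(\theta^2\lambda^a\Delta^{-2d_i})$.

**Proof:** For $i\notin F$, take the nonresonant part of Newton's equation $A^2Q_i\equiv-\partial_{q_i}U(Q)$. Polynomials in $\bar Q_i$ are resonant, so
$$\mathcal N_iu_i\equiv\sum_{j\sim i}c_{ij}u_j,\qquad\mathcal N_if:=A^2f+\widetilde{G_if}.\tag{9}$$
Here $G_i$ is a polynomial of degree $2m-2$ in $Q_i$ and $\bar Q_i$, so $G_i=O(y^2)$.

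Let $\bar f=0$, $f=O(x')$ and $\mathcal N_if=O(x)$, where $x,x'$ lie between fixed powers of $\lambda$. With $Z=A-\partial$,
$$f\equiv R^2\mathcal N_if-2RZf-R^2Z^2f-R^2(G_if)=O(x\Delta^{-2}+\theta x').$$
Since $\theta\le\lambda^{-\varepsilon}$, finitely many iterations give
$$f=O(x\Delta^{-2}).\tag{10}$$
All $u_j$ are $O(\lambda^a)$. Induction on $t$, using (9) and (10), gives $u_i=O(\lambda^a\Delta^{-2t})$ whenever $d_i\ge t$. This is the first claim.

The second claim holds on $F$ by Lemma 2. We proceed by induction on $d_i$. With $A_0=\{\cdot,H_0\}$, the definition of $w_{ij}$ gives
$$A_0^2u_i^0=\sum_{j\sim i,\ d_j=d_i-1}c_{ij}u_j^0 .$$
Therefore
$$\mathcal N_i(u_i-u_i^0)\equiv\sum_{\substack{j\sim i\\ d_j<d_i}}c_{ij}(u_j-u_j^0)+\sum_{\substack{j\sim i\\ d_j\ge d_i}}c_{ij}u_j-\widetilde{G_iu_i^0}-(A^2-A_0^2)u_i^0 .$$
Each term is $O(y^2\lambda^a\Delta^{-2d_i})$, the last one by (7). Now apply (10). ∎

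The terms of $u_i^0$ can cancel one another. The next estimate holds regardless.

**Lemma 4.** For $i\notin F$ and large $\lambda$, we have $\overline{\{u_i,v_i\}}\le-c\lambda^{-4d_i}$.

**Proof:** Write $d=d_i\ge1$. For a single term $f(I_j)\sigma_{2d}(\varphi_j)$,
$$\{f\sigma_{2d},\,k_jf\sigma_{2d-1}\}=k_jff'\,(\sigma_{2d-1}^2-\sigma_{2d}\sigma_{2d-2}).$$
Integration by parts shows that the last factor has mean $2\langle\sigma_{2d-1}^2\rangle$, where $\langle\cdot\rangle$ denotes the mean over a period. Terms from different sites Poisson-commute. Hence
$$\overline{\{u_i^0,\partial u_i^0\}}=-\frac{2(2d-a)\langle\sigma_{2d-1}^2\rangle}{r-1}\sum_{j\in F:\ \operatorname{dist}(i,j)=d}\frac{w_{ij}^2\alpha_j^2}{\iota_j}\,k_j\,\omega_j^{-4d-1}\le-c\lambda^{-4d},$$
because $2d>a$ and the sum is nonempty.

Let $x=\lambda^a\Delta^{-2d}$ and $e=u_i-u_i^0=O(\theta^2x)$. By (5), the brackets $\{u_i^0,\partial e\}$ and $\{e,\partial u_i^0\}$ are $O(\theta\lambda x^2\Delta^{1-r})$. By (4),
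$$\{e,\partial e\}=O(\theta^{5-r}\lambda x^2\Delta^{1-r}),$$
and $5-r\ge1$. The total error is thus $O(\theta\mu^{1-r-4d}\lambda^{-4d})$. This is $o(\lambda^{-4d})$, since $4d+r-1<5n$. ∎

For the rest of this subsection and in Section 3.3, suppose that $d:=\operatorname{dist}(B,F)\ge1$. Set $\rho=\lambda^{-2d}$, so that $\rho\lambda^{r/2}\le1$. Split $X_b=\bar X_b+Y_b$, where $\bar X_b=\{\bar Q_b,\cdot\}$ and $Y_b=\{u_b,\cdot\}$. Lemma 3 gives
$$u_b=O^*(\rho\lambda^{r/2-1}),\quad v_b=O^*(\rho\lambda^{r/2}),\quad\bar X_b=O^*(\lambda^{-r/2}),\quad Y_b=O^*(\rho\lambda^{-r/2}).\tag{11}$$
The *reduced generator* is
$$\mathcal L_0=A+\sum_b\gamma_b(T_b\bar X_b^2-\bar P_b\bar X_b)=:\partial+\mathcal Z .$$
The operator $\mathcal Z$ is $O(y)$ and has resonant coefficients. Direct expansion gives
$$\mathcal Z(fg)=g\mathcal Zf+f\mathcal Zg+2\sum_b\gamma_bT_b(\bar X_bf)(\bar X_bg),\tag{12}$$
$$\mathcal L-\mathcal L_0\equiv\sum_b\gamma_b\big[T_b(\bar X_bY_b+Y_bX_b)-P_bY_b-\tilde P_b\bar X_b\big].\tag{13}$$

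Let $L=\lceil(4n+5)/\varepsilon\rceil$ and $S=\sum_{t=0}^{L-1}(-\mathcal Z)^tR^{t+1}$. Then $S=O(1/\Delta)$, and telescoping gives $\mathcal L_0S=\partial R-(-\mathcal ZR)^L$. Since $\theta^L\le\lambda^{-4n-5}$,
$$\mathcal L_0Sf=\tilde f+O^*(\rho^2/\lambda)\qquad\text{whenever }f=O^*(\lambda^r).\tag{14}$$
Finally, (8) becomes
$$\mathcal L\Lambda\equiv f_1+\sum_b\gamma_b\big(T_b\{u_b,v_b\}-\tilde P_bv_b\big),\qquad f_1:=\sum_b\gamma_b(T_b\bar X_bv_b-\bar P_bv_b),\tag{15}$$
where $\bar f_1=0$.

### 3.3 Interconnection Conditions

Lemma 4 provides a drift of order $\rho^2$, while the friction terms can be as large as $\rho^2\lambda^r$. We compare all errors with a state-dependent quantity $D^2$ that the composite function will dissipate.

Let $\Omega=\theta^{1/2}\Delta$ and $f^{(s)}=(\mathcal Z/\Omega)^sf$. The operator $\mathcal Z/\Omega$ is $O(\theta^{1/2})$. Define
$$E_s=\sum_b\Big(\rho^2\big(\bar P_b^{(s)}\big)^2+\overline{\big(v_b^{(s)}\big)^2}\Big),\qquad D^2=\rho^2+\sum_{s=0}^{L-1}E_s .$$

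**Definition 1.** A function $\xi$ is *controlled* if $\xi=O^*(\rho\lambda^{r/2})$ and $|\xi|\lesssim D$. A function is *admissible* if it is a sum of boundedly many terms, each of which is either $O^*(\rho^2\lambda^{r-1})$ or equal to $\xi\xi'/(\rho\lambda)$ with $\xi,\xi'$ controlled.

**Lemma 5.**

(a) The functions $\rho\bar P_b^{(s)}$ and $(\Delta R)^tv_b^{(s)}$ are controlled for $s<L$ and $t\le L$. With $\check v_b=\theta^{1/2}\Delta Rv_b^{(1)}$,
$$|\tilde P_b-v_b-\check v_b|\lesssim D/\lambda,\qquad\overline{\check v_b^2}\le\theta D^2 .$$

(b) Every admissible $g$ satisfies $g=O^*(\lambda^{r-1})$, $|X_bg|\lesssim D/\lambda$ and $|(\mathcal L-\mathcal L_0)g|\lesssim D^2/\lambda$.

(c) The function $Sf_1$ is admissible.

**Proof:** (a) The first and last claims follow from (6) and (11). Since $u_b\equiv Rv_b$, we have $\mathcal L_0u_b\equiv v_b+\check v_b$. Also $\tilde P_b\equiv Au_b$. By (11),
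$$|(\mathcal L_0-A)u_b|\lesssim\frac\rho\lambda\Big(1+\sum_{b'}|\bar P_{b'}|\Big)\lesssim\frac D\lambda .$$

(b) A controlled $\xi$ satisfies $\bar X_b\xi=O^*(\rho)$ and $Y_b\xi=O^*(\rho^2)$. Thus $g=\xi\xi'/(\rho\lambda)$ satisfies
$$g=O^*(\rho\lambda^{r-1}),\qquad|\bar X_bg|\lesssim D/\lambda,\qquad|Y_bg|\lesssim\rho D/\lambda .$$
The same bounds hold for $g=O^*(\rho^2\lambda^{r-1})$, because $\rho\lambda^{r/2}\le1$ and $\rho\le D$. The second-order terms in (13) therefore contribute $O^*(\rho^2/\lambda)$. By (a), $|\tilde P_b|\lesssim D$ and $|P_b|\lesssim D/\rho$, which bounds the first-order terms.

(c) We have $S\bar X_bv_b=O^*(\rho/\lambda)$. Any function $g$ of this size is admissible: take $\xi=\rho$ and $\xi'=\lambda g$. Next,
$$S(\bar P_bv_b)=\sum_{t<L}(-\mathcal Z)^t(\bar P_bR^{t+1}v_b).$$
Repeated use of (12) gives
$$\mathcal Z^t(\bar P_bR^{t+1}v_b)=\frac{\theta^{t/2}}{\Delta}\sum_{j=0}^t\binom tj\bar P_b^{(j)}\,(\Delta R)^{t+1}v_b^{(t-j)}+\text{remainder}.$$
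Each term of the sum has the form $\xi\xi'/(\rho\lambda)$, by (a). Each term of the remainder contains two operators $\bar X$ and $t-1$ operators $\mathcal Z$. It is therefore $O^*(\rho y^{t-1}\Delta^{-t-1})$, hence $O^*(\rho/\lambda)$. The exponents of $\Gamma$ here do not depend on $t$. ∎

The next function converts dissipation of $E_0$ into dissipation of all the $E_s$.

**Lemma 6.** The function
$$W=\frac1\Omega\sum_{s=1}^{L-1}s(L-s)\sum_b\Big(\rho^2\bar P_b^{(s-1)}\bar P_b^{(s)}+\overline{v_b^{(s-1)}v_b^{(s)}}\Big)$$
is admissible, and $\mathcal L_0W\ge D^2-\rho^2-LE_0-o(\rho^2)$.

**Proof:** We have $W=O^*(\rho^2\lambda^{r-1})$ and $\partial W=0$. For $\xi=\rho\bar P_b$ or $\xi=v_b$, (12) gives
$$\Omega^{-1}\mathcal Z(\xi^{(s-1)}\xi^{(s)})=(\xi^{(s)})^2+\xi^{(s-1)}\xi^{(s+1)}+O^*(\rho^2/\lambda).$$
Averaging and using Young's inequality,
$$\begin{aligned}\mathcal L_0W&\ge\sum_{s=1}^{L-1}s(L-s)\big(E_s-\tfrac12E_{s-1}-\tfrac12E_{s+1}\big)-o(\rho^2)\\&=\sum_{s=1}^{L-1}E_s-\tfrac{L-1}2(E_0+E_L)-o(\rho^2).\end{aligned}$$
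Finally, $E_L=O^*(\theta^L\rho^2\lambda^r)=o(\rho^2)$. ∎

### 3.4 Stability Results

We first build a composite function on each cell.

**Proposition 1.** For large $\lambda$, there is a smooth function $J_z$ near $\mathcal C_z$ such that, in the original coordinates,
$$J_z=\Lambda+O^*(\lambda^{r-a}),\qquad\mathcal G(J_z)\le-c\lambda^{-4d},\qquad d=\operatorname{dist}(B,F).$$

**Proof:** Since $\Lambda=O(\lambda^r)$ and $\Psi-\mathrm{id}=O^*(\lambda^{-a})$, it suffices to construct such a function in the new coordinates.

*Case $d\ge1$.* Define
$$f_2=\sum_b\gamma_b\big(T_b\{u_b,v_b\}-(1-\beta T_b)v_b^2-v_b\check v_b\big).$$
Then $f_2=O^*(\rho^2\lambda^r)$, so $Sf_2$ is admissible. For constants $\eta_1,\eta_2>0$, take
$$J=\Lambda-Sf_1-Sf_2+\eta_1\rho^2H-\eta_2W.\tag{16}$$
Thus $J-\Lambda=O^*(\lambda^{r-1})$, which gives the first claim because $a\le1$.

By Lemma 5 and $|\rho^2X_bH|\lesssim\rho D$, we have $|X_bJ-v_b|\lesssim D/\lambda$. Hence $(X_bJ)^2=v_b^2+o(D^2)$. Together with (15) and Lemma 5(a), this gives
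$$\mathcal L\Lambda+\beta\sum_b\gamma_bT_b(X_bJ)^2=f_1+f_2+o(D^2).$$
By (14) and Lemma 5(b),(c),
$$\mathcal L(Sf_1+Sf_2)=f_1+f_2-\bar f_2+o(D^2).$$
By (2) and $\rho^2|\bar P_b\tilde P_b|\lesssim\rho D^2$,
$$\rho^2\mathcal LH\le\rho^2\sum_b\gamma_b(T_b-\bar P_b^2)+o(D^2).$$
Combining these estimates with Lemma 6, we obtain
$$\mathcal G(J)\le\bar f_2+\eta_1\rho^2\sum_b\gamma_b(T_b-\bar P_b^2)-\eta_2(D^2-\rho^2-LE_0)+o(D^2).\tag{17}$$

Lemma 4 applies to every bath, and some bath has $d_b=d$. Also $\beta T_b<1$ and $|\overline{v_b\check v_b}|\le\theta^{1/2}D^2$. So, for some $c_1>0$,
$$\bar f_2\le-c_1\rho^2-c_1\sum_b\overline{v_b^2}+o(D^2).$$
Choose $\eta_1$ with $\eta_1\sum_b\gamma_bT_b=c_1/2$. The first two terms of (17) are then at most $-c_2(\rho^2+E_0)+o(D^2)$, for some $c_2>0$. Choose $\eta_2=c_2/L$. For large $\lambda$,
$$\mathcal G(J)\le-\eta_2D^2+o(D^2)\le-\tfrac12\eta_2\rho^2 .$$

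*Case $d=0$.* Let $f=\sum_b\gamma_b(1-\beta T_b)v_b^2=O(\lambda^r)$ and $J=\Lambda+Rf$. By (7), $P_b=v_b+O(y\lambda^a)$. Moreover, $X_bv_b=O^*(1)$, $\mathcal L-\partial=O(y)$ and $X_bRf=O^*(\lambda^{r/2-1})$. Hence (8) gives
$$\mathcal G(J)=-\bar f+O(\theta\lambda^r).$$
For $b\in B\cap F$, Lemma 2 gives $v_b=\alpha_bk_b\omega_b^a\sigma'(\varphi_b)+O^*(\lambda^{r/2-a})$. Thus $\bar f\ge c\Delta^r\ge c\mu^4\lambda^r$. Since $\theta=o(\mu^4)$, we get $\mathcal G(J)\le-1$ for large $\lambda$. ∎

#### 3.4.1 Uniform Global Recurrence

Set
$$d_*=\max\{1,\max_i\operatorname{dist}(i,B)\},\qquad\zeta=\frac{4d_*}r=\frac{2d_*(m-1)}m .$$

**Theorem 1.** Let Assumption 1 hold, and let $0<\beta<1/\max_bT_b$.

(a) There is a smooth $V\ge1$ with $\log V=(\beta+o(1))H$ at infinity and
$$\mathcal LV\le-cV/(\log V)^\zeta$$
outside a compact set.

(b) There is a bounded open set whose hitting time $\tau$ satisfies, for all $x$ and $t$,
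$$\mathbb P_x(\tau>t)\le Ce^{\beta H(x)}\exp\big(-ct^{1/(1+\zeta)}\big).$$

(c) System (1) has a steady state. Every steady state $\pi$ satisfies $\int e^{\beta H}d\pi<\infty$.

**Proof:** (a) For each $z$, let
$$K_z=H_0-\Lambda+\frac1r\sum_i\iota_ik_i^r=(r-1)\sum_i\iota_i\int_{k_i}^{\omega_i}s^{r-2}(s-k_i)\,ds .$$
The integral formula shows that, on $\mathcal C_z$ and for some $c_0>0$,
$$c_0|\omega-k|_\infty^r\le K_z\le C\lambda^{r-2}|\omega-k|^2.\tag{18}$$
Let $\Phi_z=J_z-\frac1r\sum_i\iota_ik_i^r+\frac12c_0y^r$. It differs from $J_z$ by a constant, and Proposition 1 gives
$$\Phi_z=H_0-K_z+\tfrac12c_0y^r+o(y^r).\tag{19}$$
Take a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Put $\chi_z=\prod_i\chi((\omega_i-k_i)/y)$, which is smooth and $O(1)$. For a large $\lambda_0$, define
$$V=1+\sum_{|z|\ge\lambda_0}\chi_ze^{\beta\Phi_z}.$$

Fix a state with $|\omega|$ large. Only indices with $|z|\asymp|\omega|$ contribute, so there are at most $C|\omega|^n$ terms. For each of them, $\lambda^{1/2}\le y=o(\lambda)$. Hence (19) gives $V\le e^{(\beta+o(1))H_0}$.

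For a lattice point $z$ nearest to $\omega$, Lemma 1 gives $|\omega-k|\le C\lambda\Gamma^{-3}$. Then $\chi_z=1$. By (18), $K_z\le C\lambda^r\Gamma^{-6}=o(y^r)$, because $y^r=\lambda^r\Gamma^{-r}$. Thus $V-1\ge e^{\beta H_0}$.

Derivatives of $\chi_z$ vanish unless $|\omega-k|_\infty\ge y$. In that region, (18) and (19) give
$$\Phi_z\le H_0-\tfrac14c_0y^r\le H_0-c|\omega| .$$
The factors produced by differentiating the cutoffs grow at most polynomially. So (3) and Proposition 1 yield
$$\mathcal LV\le-c|\omega|^{-4d_*}(V-1)+C|\omega|^Ce^{\beta H_0-c|\omega|}\le-c'|\omega|^{-4d_*}V .$$
Since $\log V\asymp|\omega|^r$, this proves (a).

(b) Take a bounded open set outside which (a) holds and $V\ge e$. Stopped at $\tau$, the process $V$ is a supermartingale. It therefore reaches the level $e^u$ before $\tau$ with probability at most $V(x)e^{-u}$. Until then, $\mathcal LV\le-cu^{-\zeta}V$. Hence
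$$\mathbb P_x(\tau>t)\le V(x)\big(e^{-u}+e^{-ctu^{-\zeta}}\big).$$
Choose $u=t^{1/(1+\zeta)}$, and use (a) with a smaller $\beta$ so that $V\le Ce^{\beta H}$.

(c) By (a) with a slightly larger $\beta$, we have $\mathcal LV\le C-e^{\beta H}$ everywhere. Thus
$$\frac1t\int_0^t\mathsf P_se^{\beta H}(x)\,ds\le C+\frac{V(x)}t .$$
The time averages are tight, and the Krylov–Bogoliubov theorem gives a steady state. If $\pi$ is any steady state, replace $e^{\beta H}$ by $\min\{e^{\beta H},j\}$ on the left. Invariance and the reverse Fatou lemma, as $t\to\infty$, give $\int\min\{e^{\beta H},j\}\,d\pi\le C$. Let $j\to\infty$. ∎

#### 3.4.2 Convergence to the Steady State

**Definition 2.** A *synchrony subspace* is a linear subspace $\mathcal E\subset\mathbb R^n$ that contains $\mathbf e_b$ for all $b\in B$ and satisfies $\nabla U(\mathcal E)\subset\mathcal E$. System (1) is *ergodic* if there is a steady state $\pi$ with $\|\mathsf P_t(x,\cdot)-\pi\|_{TV}\to0$ for every $x$.

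**Theorem 2.** Let Assumption 1 hold, and let all $U_i$ be even. The following are equivalent:

(i) the only synchrony subspace is $\mathbb R^n$;

(ii) Hörmander's condition holds;

(iii) system (1) is ergodic.

In that case the steady state is unique and has a smooth density. Moreover, for $0<\beta<1/\max_bT_b$,
$$\|\mathsf P_t(x,\cdot)-\pi\|_{TV}\le Ce^{\beta H(x)}\exp\big(-ct^{1/(1+\zeta)}\big).\tag{20}$$

**Proof:** *(i) implies (ii).* Let $\mathfrak m$ be the module generated by $\mathfrak h$ over the smooth functions. It is a Lie algebra, it is stable under brackets with the drift, and it contains the friction field. Hence it is stable under brackets with $\{\cdot,H\}$.

Let $\mathcal P$ be the space of polynomials $f$ with $\{f,\cdot\}\in\mathfrak m$. It contains the constants and the $q_b$. It is closed under Poisson brackets and under $\{\cdot,H\}$. We claim that
$$\mathcal E_0=\{x\in\mathbb R^n:x\cdot q\in\mathcal P\}$$
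is a synchrony subspace.

For $x\in\mathcal E_0$, both $x\cdot p$ and $x\cdot\nabla U$ lie in $\mathcal P$. In particular, $\mathcal P$ is stable under $x\cdot\nabla_q$. Apply this derivative $2m-3$ times to $x\cdot\nabla U$. Since the $U_i$ are even, we obtain
$$\sum_j\kappa_jx_j^{2m-2}q_j^2\in\mathcal P.\tag{21}$$
Differentiating (21) along other vectors of $\mathcal E_0$ shows that $\mathcal E_0$ is invariant under $\operatorname{diag}(\kappa_jx_j^{2m-2})$. It is therefore invariant under the spectral projections of this matrix, and so under restriction to the support of $x$. It follows that two nonzero vectors of minimal support in $\mathcal E_0$ are proportional or have disjoint supports, and that such vectors span $\mathcal E_0$.

Let $x$ be such a vector, with support $\Sigma$. By minimality, $\kappa_jx_j^{2m-2}$ is constant on $\Sigma$. Bracketing (21) with $H$ gives $\sum_{j\in\Sigma}q_jp_j\in\mathcal P$. So the polynomials in $q$ that lie in $\mathcal P$ are stable under the Euler operator $\sum_{j\in\Sigma}q_j\partial_{q_j}$.

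The terms of $x\cdot\nabla U$ of degree $s\ge3$ involve only variables in $\Sigma$, so they have eigenvalue $s$ for this operator. The linear terms have eigenvalues $0$ or $1$. Hence $x\cdot\nabla U^{[s+1]}\in\mathcal P$ for each homogeneous part $U^{[s+1]}$ of $U$ of degree $s+1\ge2$. Differentiating $s-1$ times along $x$ gives $\nabla U^{[s+1]}(x)\in\mathcal E_0$. Thus $\nabla U(tx)\in\mathcal E_0$ for all real $t$. The map $\nabla U$ is additive on vectors with disjoint supports, which proves the claim.

By (i), $\mathcal E_0=\mathbb R^n$. All coordinates $q_j,p_j$ then lie in $\mathcal P$, which gives (ii).

*(ii) implies (iii) and (20).* By (R1), the kernels are strong Feller. First set all temperatures equal to $1$, so that the Gibbs measure $\pi_0\propto e^{-H}$ is invariant. Given a nonempty open set $\mathcal O$, let $\mathcal A$ be the set of $x$ with $\mathsf P_j(x,\mathcal O)=0$ for all integers $j\ge1$. Then $\mathsf P_1(\cdot,\mathcal A)=1$ on $\mathcal A$. By invariance of $\pi_0$, it vanishes almost everywhere off $\mathcal A$. Being continuous, it is identically $0$ or identically $1$. The second case would give $\pi_0(\mathcal O)=0$. Hence $\mathcal A=\emptyset$.

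The noise is additive and solutions depend continuously on its path. So the support of $\mathsf P_j(x,\cdot)$ does not depend on the positive temperatures. At the original temperatures, every nonempty open set is therefore accessible from every point at an integer time.

By (R1), the density of $\mathsf P_1$ has a positive lower bound on some product $\mathcal O\times\mathcal O'$ of open sets. By continuity and compactness, for each compact set there are $j_0$ and $c>0$ such that
$$\sum_{j\le j_0}\mathsf P_j(x,\cdot)\ge c\operatorname{Leb}(\cdot\cap\mathcal O')$$
on that set. Thus $\mathsf P_1$ is irreducible and compact sets are petite. Apply (R2) with Theorem 1(a) for a smaller $\beta$, and with $\phi(v)=c(v+v_0)/\log^\zeta(v+v_0)$ for large $v_0$. This gives (20), and hence uniqueness.

*(iii) implies (i).* Let $\mathcal E$ be a proper synchrony subspace, and let $x^\perp$ be the component of the state orthogonal to $\mathcal E\times\mathcal E$. Noise and friction act within $\mathcal E$, and $\nabla U$ is locally Lipschitz and preserves $\mathcal E$. Along each path, $|\dot x^\perp|\le C|x^\perp|$ on bounded time intervals. So $x^\perp$ vanishes either always or never. The laws started inside and outside $\mathcal E\times\mathcal E$ remain mutually singular, which contradicts (iii). ∎

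## 4. Applications to Lattices and Networks with Undamped Orbits

In this section $c_{ij}=1$, and all $U_i$ equal one even polynomial $U_0$. For the $\varphi^4$ model, with a single or double well, the rate in (20) is $\exp(-ct^{1/(1+d_*)})$.

### 4.1 Lattices of Identical Oscillators

Call a partition of the sites *balanced* if every bath forms its own class, and any two sites of one class have equally many neighbors in each other class.

**Proposition 2.** Under Assumption 1, the network is ergodic if and only if the only balanced partition is the partition into single sites. This holds in each of the following cases:

(a) distinct sites have distinct vectors of distances to the baths;

(b) the graph is a finite connected subset of $\mathbb Z^\nu$ with nearest-neighbor edges, and $B$ contains every site $i$ for which $i-\mathbf e_1$ is not a site.

**Example 1.** Case (b) covers a box in any dimension between a hot face and a cold face. It also covers a connected domain of any shape, with baths of arbitrary positive temperatures on its boundary. Case (a) covers a square with just two baths, at adjacent corners. If the two baths are at opposite corners, reflection in the diagonal gives a nontrivial balanced partition. That network is not ergodic, but Theorem 1 still applies. □

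**Proof of Proposition 2:** The vectors that are constant on the classes of a balanced partition form a synchrony subspace. By Theorem 2, a nontrivial balanced partition excludes ergodicity.

Conversely, the space $\mathcal E_0$ from the proof of Theorem 2 has a basis of disjointly supported vectors with entries in $\{0,\pm1\}$. It is invariant under the linear part of $\nabla U$, and so under the graph Laplacian $\Delta_G$. It therefore contains $(n\,\mathrm{Id}-\Delta_G)^n\mathbf e_b$, whose entries are all positive. Hence $\mathcal E_0$ consists of the vectors that are constant on the classes of some partition. This partition is balanced, because $\mathcal E_0$ contains the $\mathbf e_b$ and is invariant under $\Delta_G$. If it must be trivial, then $\mathcal E_0=\mathbb R^n$ and Hörmander's condition holds.

For (a), induction on the radius shows that every ball around a bath is a union of classes of any balanced partition. So the sites of one class have the same distances to the baths.

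For (b), suppose inductively that all sites with first coordinate less than $t$ form their own classes. Let $i\notin B$ have first coordinate $t$. Any other site of its class would be adjacent to $i-\mathbf e_1$ and have first coordinate at least $t$. There is no such site. ∎

### 4.2 Recurrence without Deterministic Dissipation

**Proposition 3.** Consider the box $\{1,\dots,6\}\times\{1,\dots,M\}^{\nu-1}$, with baths on the planes $i_1=2$ and $i_1=5$. With friction but no noise, it has periodic orbits of arbitrarily large energy. At all positive temperatures, it is ergodic and satisfies (20) with $d_*=1$.

**Proof:** Let $x$ take the values $(1,0,-1,-1,0,1)$ along the first coordinate and be constant along the others. Then $\Delta_Gx=x$, and $x$ vanishes on $B$. Hence $q(t)=s(t)x$ solves the noiseless equations whenever $\ddot s=-U_0'(s)-s$. These solutions are periodic at all large energies. On the other hand, the distances to the baths determine the site, so Proposition 2(a) applies. ∎

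In this network, no function decreases strictly along the noiseless flow outside a compact set. Some effect of the noise, such as the one in Lemma 4, is therefore indispensable for Theorem 1.

## 5. Conclusions

Every connected network satisfying Assumption 1 returns to a bounded set and has a steady state. For even pinning, synchrony is the only obstruction to ergodicity. The certificate is assembled from composite functions on resonant cells, and its strict decrease comes from an Itô term that survives destructive interference. We do not claim that the exponent $1/(1+\zeta)$ is optimal. The classification of all steady states in the presence of synchrony remains open, as do extensions to nonlinear springs and to rotors on general graphs.

## Appendix

**Proof of Lemma 1:** Put $M=\lambda^\varepsilon$, $\mu_s=\lambda^{-\varepsilon(20n)^{n-s}}$ and $k^0=z$. Suppose that $k^s$ is orthogonal to linearly independent integer vectors $\ell_1,\dots,\ell_s$ of norm at most $M$. If no integer $\ell$ with $|\ell|\le M$ satisfies $0<|\ell\cdot k^s|<\mu_s\lambda$, stop and take $(k,\mu)=(k^s,\mu_s)$.

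Otherwise, let $\ell_{s+1}$ be such a vector. Its component $\ell'$ orthogonal to $\ell_1,\dots,\ell_s$ is nonzero. Nonzero Gram determinants of integer vectors are at least one, so $|\ell'|\ge M^{-s}$. Put
$$k^{s+1}=k^s-\frac{\ell_{s+1}\cdot k^s}{|\ell'|^2}\,\ell' .$$
This vector is orthogonal to $\ell_1,\dots,\ell_{s+1}$, and $|k^{s+1}-k^s|\le M^s\mu_s\lambda$.

The procedure stops at some $s\le n$. If $s=0$, then $k=z$. Otherwise $\mu_{s-1}=\mu^{20n}$ and $M\le1/\mu$ give $|k-z|\le n\lambda\mu^{19n}$. For large $\lambda$, this implies $k\ne0$ and $k_i>-\mu\lambda$. Taking $\ell=\mathbf e_i$ then shows that $k_i\ge0$. ∎

**Proof of Lemma 2:** Let $x=\lambda^{r-a}$. The function $H-H_0$ is a polynomial in $q$ of degree at most $2m-1$, so it is $O(x)$. Starting from $\Psi_0=\mathrm{id}$ and $N_0=0$, suppose that
$$H\circ\Psi_s=H_0+N_s+\mathcal R_s,$$
with $N_s=O(x)$ resonant and $\mathcal R_s=O(\theta^sx)$.

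Let $g=R\mathcal R_s$. By (4), the vector field $\{\cdot,g\}$ is $O(\theta^s\delta)$, where $\delta=xy^{1-r}/\Delta$. We have $\delta\le\Gamma^4\lambda^{-a}\le\theta$ for large $\lambda$. Its flow $\psi^t$ is canonical and satisfies $\psi^t-\mathrm{id}=O(\theta^s\delta)$ for $0\le t\le1$. Using $f\circ\psi^1-f=\int_0^1\{f,g\}\circ\psi^t\,dt$, we obtain:

- $\Lambda\circ\psi^1=\Lambda-\tilde{\mathcal R}_s+O(\theta^{s+1}x)$, because $\{\Lambda,g\}=-\partial g\equiv-\tilde{\mathcal R}_s$;
- $H_0-\Lambda$ changes by $O(y\theta^sx/\Delta)=O(\theta^{s+1}x)$, because its vector field is $O(y)$;
- $N_s+\mathcal R_s$ changes by $O(\theta^s\delta x)=O(\theta^{s+1}x)$.

The induction continues with $\Psi_{s+1}=\Psi_s\circ\psi^1$ and $N_{s+1}=N_s+\bar{\mathcal R}_s$.

For each fixed $s$, we have $\Psi_s-\Psi_1=O(\theta\delta)$ and $N_s-N_1=O(\theta x)$. Since $\theta\to0$, there are thresholds $\lambda_s\uparrow\infty$ with the following property. For $\lambda\ge\lambda_s$, on the ball of radius $s$ in scaled coordinates, the $C^s$ norms of $\Psi_s-\Psi_1$, $N_s-N_1$ and $\mathcal R_s$ are at most $\delta$, $x$ and $\theta^{s-1}x$, respectively. Take $(\Psi,N)=(\Psi_s,N_s)$ for $\lambda_s\le\lambda<\lambda_{s+1}$. Then $\Psi-\mathrm{id}=O(\delta)$ and $N=O(x)$. Since $\theta\le\lambda^{-\varepsilon}$, the remainder is $O(\lambda^{-j})$ for every $j$. ∎
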